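\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{corr}[thmm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}\def\NN{\mathbb N}\def\ZZ{\mathbb Z}
\def\bP{\mathbf P}\def\bF{\mathbf F}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\g{\gamma}\def\w{\omega}\def\ve{\varepsilon}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[A power saving for closed geodesics]{Counting closed geodesics with a power saving on rank one manifolds without focal points}
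\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed rank one Riemannian manifold without focal points, of any dimension at least two, and let $h$ be the topological entropy of its geodesic flow. We prove that the number of free-homotopy classes containing a closed geodesic of length at most $t$ is
\[\li(e^{ht})+O(e^{(h-\delta)t})\]
for some $\delta>0$. The same formula holds on every closed manifold without conjugate points whose Green bundles are transverse on a nonempty open set and whose measures of maximal entropy have full support.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold, $h$ the topological entropy of its geodesic flow, and $P(t)$ the set of free-homotopy classes that contain a closed geodesic of length at most $t$. In negative curvature, Margulis \cite{Mar} proved that
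\begin{equation}\label{e:mar}
\#P(t)\sim \frac{e^{ht}}{ht}.
\end{equation}
As in the prime number theorem, the natural main term is $\li(e^{ht})$, where $\li(x)=\int_2^x du/\log u$, and one asks for an error term that saves a power of $e^{ht}$:
\begin{equation}\label{e:main}
\#P(t)=\li(e^{ht})+O(e^{(h-\delta)t})\qquad\text{for some }\delta>0.
\end{equation}

In constant negative curvature, \eqref{e:main} follows from the Selberg trace formula. Pollicott and Sharp \cite{PS} proved it for negatively curved surfaces, using Dolgopyat's estimates for transfer operators \cite{Dol}. In higher dimensions it was obtained under a pinching condition by Giulietti, Liverani and Pollicott \cite{GLP}, and under a condition on Pesin sets by Stoyanov \cite{St1}. Stoyanov's preprint \cite{St2} treats all contact Anosov flows. All of these results require uniform hyperbolicity.

For rank one manifolds of nonpositive curvature, Knieper \cite{Kn1,Kn2} found the order of magnitude of $\#P(t)$ and proved that the measure of maximal entropy (MME) is unique, and Ricks \cite{Ri} established \eqref{e:mar}. Wu \cite{Wu1} extended \eqref{e:mar} to rank one manifolds without focal points. Climenhaga, Knieper and War \cite{CKW2} proved it for a class of manifolds without conjugate points that includes all surfaces of genus at least two. Wu \cite{Wu2} proved it for uniform visibility manifolds with continuous Green bundles and a hyperbolic closed geodesic. These proofs use mixing of the MME and give no rate. To our knowledge, no error term was known for general rank one manifolds, even for nonpositively curved surfaces.

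In this paper we prove \eqref{e:main} for all rank one manifolds without focal points. There are two difficulties. The first is that the flow has no finite Markov partition. We construct a flow box all of whose returns are exactly Markov. They form a free semigroup, which codes all but an exponentially small proportion of the closed geodesics. This is an exact form of the closing lemmas in \cite{Ri,CKW2,Wu1}. It is modelled on Young's towers \cite{You} and on the nice sets of complex dynamics \cite{RL,Dob}.

The second difficulty is that Dolgopyat's method needs non-integrability at a prescribed small scale, while the invariant foliations are not smooth and the expansion is neither uniform nor conformal. We work with the mixed Hessian of the distance function along a coded segment. If this function is small compared with its $C^r$ norm, then lengthening the segment reduces the $C^r$ norm at a rate proportional to $r$. But Jacobi fields grow at a bounded exponential rate, so for large $r$ this cannot happen often. Playing high derivatives against a fixed growth rate is an idea of Yomdin \cite{Yom}. It lets us avoid Lyapunov exponents and Pesin sets. Measuring the scale by the oscillation of the temporal distance follows Stoyanov \cite{St1} and Tsujii and Zhang \cite{TZ}; the latter also use $C^\infty$ smoothness, for three-dimensional Anosov flows. The last two sections adapt the arguments of \cite{Dol}, \cite{Ru} and \cite{PS}.

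\subsection{Statement of main results}
All manifolds are connected, of class $C^\infty$ and of dimension at least two. The geodesic flow on the unit tangent bundle $SM$ is denoted by $\phi^t$. A vector has \emph{rank one} if its geodesic carries no nonzero parallel perpendicular Jacobi field, and $M$ has rank one if such a vector exists.

\begin{thmm}\label{A}
Let $M$ be a closed rank one Riemannian manifold without focal points. Then there is $\delta>0$ such that
\[\#P(t)=\li(e^{ht})+O(e^{(h-\delta)t})\qquad\text{as }t\to\infty.\]
\end{thmm}

This includes all closed rank one manifolds of nonpositive curvature. It is a special case of the next theorem, which assumes neither visibility nor continuity of the Green bundles.

\begin{thmm}\label{B}
Let $M$ be a closed Riemannian manifold without conjugate points. Suppose that
\begin{enumerate}
\item[(H1)] the Green bundles are transverse on a nonempty open subset of $SM$;
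\item[(H2)] every measure of maximal entropy has full support.
\end{enumerate}
Then \eqref{e:main} holds.
\end{thmm}

\begin{corr}\label{C}
Let $M$ be a closed manifold without conjugate points. Then \eqref{e:main} holds in each of the following cases.
\begin{enumerate}
\item $M$ is a surface of genus at least two satisfying \textup{(H1)}.
\item $M$ is a uniform visibility manifold with continuous Green bundles and a hyperbolic closed geodesic.
\end{enumerate}
\end{corr}

\begin{remark}
The number $\delta$ cannot be bounded below in terms of $h$ and $\dim M$. On a hyperbolic surface, a small Laplace eigenvalue $s(1-s)$ contributes $\li(e^{st})$ to $\#P(t)$, and $s$ can be arbitrarily close to $h=1$; see \cite[Chapters 8 and 9]{Bus}. Our proof gives no explicit value of $\delta$. Also, we do not know whether (H1) holds on every surface of genus at least two without conjugate points. If it fails for some surface, we do not improve on \cite{CKW2} for that surface.
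\end{remark}

Section 2 collects the geometric background. Sections 3 and 4 construct the coding and its Gibbs measure. Section 5 contains the main new estimate. It is used in Section 6 to bound the transfer operators, and the theorems are proved in Section 7.

\section{Geometric and ergodic background}
Until the end of the proof of Theorem \ref{B}, $M$ satisfies its hypotheses. We write $M=X/\Gamma$, where $X$ is the universal cover. The geodesic with initial vector $\zeta$ is $c_\zeta$, and $[x,y]$ is the unique geodesic segment from $x$ to $y$ in $X$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Green bundles and axes}
Let $J_\zeta(t)$ be the perpendicular Jacobi tensor along $c_\zeta$ with $J_\zeta(0)=0$ and $J'_\zeta(0)=I$. Let $U_t(\zeta)$ be the Hessian of $d(\cdot,c_\zeta(t))$ at $c_\zeta(0)$, restricted to $\zeta^\perp$. The following facts are classical \cite{Eb,Es}. For $t\ge1$, both $U_t(\zeta)$ and $J_\zeta'(t)J_\zeta(t)^{-1}$ are uniformly bounded. As $t\to\infty$, $U_t(\zeta)$ decreases to a limit $U(\zeta)$, and
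\[U_t(\zeta)-U(\zeta)=\int_t^\infty (J_\zeta^*J_\zeta)^{-1}(s)\,ds,\qquad U(\zeta)+U(-\zeta)\ge0 .\]
The \emph{Green bundles} are the graphs of $-U(\zeta)$ and $U(-\zeta)$. They are transverse exactly when $U(\zeta)+U(-\zeta)$ is positive definite. Integrating over $[t,t+1]$ and using the bound on $J'J^{-1}$ gives, for $t\ge1$,
\begin{equation}\label{e:jac}
\|J_\zeta(t)\|\le e^{Ct},\qquad \|J_\zeta(t)^{-1}\|^2\le C\|U_t(\zeta)-U(\zeta)\|\le C.
\end{equation}
The mixed Hessian of $d$ at $(c_\zeta(0),c_\zeta(t))$ is $-J_\zeta(t)^{-1}$ on perpendicular directions and vanishes on tangential ones. Moreover, for each $k$, the derivatives of $d$ of order at most $k$ at this pair are bounded by $e^{C_kt}$. To see this, differentiate $\exp_x(\exp_x^{-1}y)=y$. The derivatives of $\phi^t$ grow at most exponentially, and \eqref{e:jac} bounds the inverse of $d\exp_x$.

Every $\g\in\Gamma\setminus\{1\}$ has an axis. All its axes are translated by the same amount $\ell_\infty(\g)=\lim_k d(x,\g^kx)/k$, and their union is connected; see \cite{CS} and \cite[Lemmas 2.1 and 2.2]{IK}. Thus $\#P(t)$ counts the nontrivial conjugacy classes with $\ell_\infty\le t$.

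\subsection{Entropy gap}
An ergodic MME exists by \cite{New}. By (H2), the vectors with dense forward orbit in $SM$ are therefore residual. Also $h>0$, since otherwise a closed geodesic would carry an MME. For a base point $p\in X$, put $\ell(\g)=d(p,\g p)$. By Freire and Ma\~n\'e \cite{FM}, the series $\sum_\Gamma e^{-s\ell(\g)}$ has critical exponent $h$.

\begin{lemma}\label{gap}
Let $\cU\subset SX$ be open and nonempty, and let $R>0$. Let $\Gamma_0$ consist of those $\g$ for which either $\ell(\g)\le 2R$, or some segment from $B(p,R)$ to $B(\g p,R)$ has no tangent vector in $\Gamma\cU$. Then $\sum_{\Gamma_0}e^{-h_0\ell(\g)}<\infty$ for some $h_0\in(0,h)$.
\end{lemma}

\begin{proof}
Fix $\ve$ smaller than half the injectivity radius. Among the vectors of $SM$ whose orbits avoid the projection of $\cU$ during $[0,t]$, take a maximal $(t,\ve)$-separated set $Y_t$. Consider the measures equidistributed on the orbit segments of length $t$ from $Y_t$. By the proof of the variational principle \cite[Proposition 4.3.12]{FH}, one of their limits has entropy at least $\limsup t^{-1}\log\#Y_t$. This limit gives no mass to the projection of $\cU$. By (H2), $\limsup t^{-1}\log\#Y_t<h$.

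A segment as in the statement, with length in $[t,t+1)$, is $\ve$-shadowed for time $t$ by a lift of an element of $Y_t$. Each element has boundedly many lifts based in $B(p,R+1)$, and each lift determines $\g p$ up to bounded distance. Hence these segments account for at most $C\#Y_t$ elements $\g$.
\end{proof}

\subsection{A local cross-section}
Being a pointwise limit of continuous sections, $U$ is continuous at a residual set of points. By (H1), we can therefore choose $\zeta_0\in SX$ so that its forward orbit is dense in $SM$, $U$ is continuous at $\pm\zeta_0$, and the forms $Q^\pm=U(\pm\zeta_0)$ have positive definite sum. Let $p$ be its foot point. Since $U\le U_t\le U_T$ for $t\ge T$, and $U_T$ is continuous, \eqref{e:jac} gives
\begin{equation}\label{e:limit}
U_t(\zeta)\to Q^\pm\quad\text{and}\quad J_\zeta(t)^{-1}\to0\qquad\text{as }\zeta\to\pm\zeta_0,\ t\to\infty.
\end{equation}

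Choose linear coordinates on $\zeta_0^\perp$ in which $Q^++Q^-=I$, and identify $x\in\zeta_0^\perp$ with $\exp_px$. The symbols $|\cdot|$ and $\nabla$ refer to these coordinates. Given $T,\rho>0$, let $D=\{|x|\le10\rho\}$. For $x,y\in D$ define
\[\beta_z(x)=d(x,z),\quad \kappa(z)=\nabla\beta_z(0),\quad \Phi_\g(x,y)=d(x,\g y),\quad G_\g=\partial_x\partial_y\Phi_\g .\]
Up to sign, $\kappa(z)$ is the transverse component of the direction from $p$ to $z$. The future and past cones are
\begin{align*}
\bF_s&=\{z\in X: d(p,z)\ge T,\ \angle_p(\zeta_0,z)<\pi/2,\ |\kappa(z)|<s\rho\},&\bF&=\bF_3,\\
\bP_s&=\{z\in X: d(p,z)\ge T,\ \angle_p(-\zeta_0,z)<\pi/2,\ |\kappa(z)|<s\rho\},&\bP&=\bP_3.
\end{align*}
Call two unit vectors \emph{close} if their distance is at most $\sqrt\rho$. The second derivatives of $d$ are bounded at distance at least one. So moving the endpoints of a long segment by $O(\rho)$ changes its end directions by $O(\rho)$. In particular, for small $\rho$, the direction from a point of $D$ to a point of $\bF$ is close to $\zeta_0$.

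Put $\epsilon_0=10^{-6}$ and $\theta=10^{-2}$. By \eqref{e:limit}, and because $\zeta_0$ is not periodic in $SM$, we can fix $T\ge10$ and then $\rho$ so that $D$ has diameter at most $1/10$ in both metrics and the following hold.
\begin{enumerate}
\item[(L1)] Suppose $d(p,z)\ge T$ and the direction from some point of $D$ to $z$ is close to $\pm\zeta_0$. Then $\|\nabla^2\beta_z-Q^\pm\|\le\epsilon_0$ on $D$. If moreover $z\in\g D$, then $\|G_\g\|\le\epsilon_0$ on $D\times D$.
\item[(L2)] If $\zeta$ and $\g^{-1}\phi^t\zeta$ are both close to $\zeta_0$ and $\g\ne1$, then $|t|\ge T+3$.
\end{enumerate}
Define
\[\cR=\{\g\in\Gamma:\g p\in\bF_2,\ \g^{-1}p\in\bP_2\}.\]
Our statements have time-reversed versions, in which $\bF$ and $\bP$ are exchanged and group elements are inverted. We use these without further comment.

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $z'\in\bP$ and $z\in\bF$. Then $\beta_{z'}+\beta_z$ has a unique critical point $\xi(z',z)$ in $D$. The segment $[z',z]$ passes through it, and
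\[|\xi(z',z)+\kappa(z')+\kappa(z)|\le\rho/100.\]
\item Let $\g\in\cR$ and $z\in\bF\cup D$. Then $\g z\in\bF$,
\[|\kappa(\g z)-\kappa(\g p)|\le\rho/100,\qquad d(p,\g z)\ge\ell(\g)+d(p,z)-1.\]
\item Suppose $[z',z]$ crosses $D$ and then $\g D$, where $\g\ne1$, with tangent vectors close to $\zeta_0$ and $\g\zeta_0$. Then
\[|\kappa(\g p)-\kappa(z)|\le\rho/100,\qquad|\kappa(\g^{-1}p)-\kappa(\g^{-1}z')|\le\rho/100.\]
In particular, $\g\in\cR$ if $z\in\bF_{3/2}$ and $\g^{-1}z'\in\bP_{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Hessian of $\beta_{z'}+\beta_z$ is within $2\epsilon_0$ of $I$, and its gradient at $0$ has norm less than $6\rho$. This gives the critical point and the estimate. At this point, the direction arriving from $z'$ and the direction leaving for $z$ have the same component along $D$. Both are close to $\zeta_0$, so they agree.

(2) By (L2), $\ell(\g)\ge T+3$. For $z\in D$, use $\partial_z\kappa(\g z)=G_\g(0,z)$ and (L1). For $z\in\bF$, part (1) shows that $[p,\g z]$ passes through a point $\g y\in\g D$. Then $\kappa(\g z)=\kappa(\g y)$ and $d(p,\g z)=d(p,\g y)+d(y,z)$.

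(3) Let $x$ and $\g y$ be the crossing points. They are at least $T+3$ apart by (L2). The functions $\beta_{\g y}$ and $\beta_z$ have the same gradient at $x$. By (L1), $|\kappa(\g y)-\kappa(z)|\le20\epsilon_0\rho$ and $|\kappa(\g p)-\kappa(\g y)|\le10\epsilon_0\rho$. The other estimate is the time reversal of this one.
\end{proof}

Let $u,v\in\cR$ and $x,z\in D$. The segment $[x,uvz]$ passes through $uy$, where $y=\xi(u^{-1}x,vz)$. Differentiating $\partial_2\Phi_u(x,y)+\partial_1\Phi_v(y,z)=0$ gives
\begin{equation}\label{e:prod}
G_{uv}(x,z)=-G_u(x,y)K^{-1}G_v(y,z),\qquad K=\partial_2^2\Phi_u+\partial_1^2\Phi_v,
\end{equation}
and $\|K-I\|\le2\epsilon_0$. By \eqref{e:jac} there is $\Lambda$ such that, for $\g\in\cR$, all singular values of $G_\g$ lie in $[2e^{-\Lambda\ell(\g)},\epsilon_0]$. Hence
\begin{equation}\label{e:slopes}
e^{-\Lambda\ell(v)}\le\frac{\|G_{uv}(x,z)\|}{\|G_u(x,y)\|}\le\theta,\qquad
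e^{-\Lambda\ell(u)}\le\frac{\|G_{uv}(x,z)\|}{\|G_v(y,z)\|}\le\theta .
\end{equation}

Finally, fix an open neighborhood $\cU$ of $\zeta_0$, of diameter at most $\rho$, so small that
\[c_\zeta(t)\in\bF_{1/10}\quad\text{and}\quad c_\zeta(-t)\in\bP_{1/10}\qquad(\zeta\in\cU,\ t\ge T+1).\]
Let $\Gamma_0$ and $h_0$ be given by Lemma \ref{gap} with $R=\diam M+3T+10$.

\section{Closing lemma and coding}
In this section we reduce the count of closed geodesics to a count of words.

\subsection{Closing lemma}
Let $\cS$ be the semigroup generated by
\[\cG=\{\g\in\cR:\ \g\bF_{3/2}\cap\bF_1\ne\emptyset,\ \g^{-1}\bP_{3/2}\cap\bP_1\ne\emptyset\},\]
and put
\[\bF_*=\bF_1\cup\cS\bF_1,\qquad\bP_*=\bP_1\cup\cS^{-1}\bP_1.\]
By Lemma \ref{local}(2), $w(\bF\cup D)\subset\bF_{1.1}$ for $w\in\cS$. Hence $\cS\subset\cR$ and $\bF_*\subset\bF_{1.1}$. The same lemma shows that
\begin{equation}\label{e:core}
\g p\in\bF_{0.9}\ \text{ and }\ \g^{-1}p\in\bP_{0.9}\quad\Longrightarrow\quad\g\in\cS.
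\end{equation}
By construction, $w\bF_*\subset\bF_*$ and $\bP_*\subset w\bP_*$ for $w\in\cS$.

We say that $[z',z]$ \emph{visits} $g\in\Gamma$ if $z'\in g\bP_*$ and $z\in g\bF_*$. The segment then crosses $gD$, and by (L2) the visits are strictly ordered by their crossing times. A segment that is tangent to $g\cU$ at distance at least $T+1$ from both ends visits $g$.

\begin{lemma}[Closing lemma]\label{closing}
If a segment visits $g$ and later $g'$, then $g^{-1}g'\in\cS$.
\end{lemma}

\begin{proof}
After a translation, $[z',z]$ visits $1$ and later $\g$. By Lemma \ref{local}(3), $\g\in\cR$. We use induction on $\ell(\g)$, whose values form a discrete set. If $\g\in\cG$ we are done. Otherwise, by time reversal, we may assume that $\g\bF_{3/2}\cap\bF_1=\emptyset$.

Then $z\notin\bF_1$, so $z\in g\bF_*$ for some $g\in\cG$, and $g\neq\g$. Since $z'\in\bP_*\subset g\bP_*$, the segment visits $g$. If it visits $g$ before $\g$, then $g^{-1}\g\in\cR$, and $\ell(g^{-1}\g)<\ell(\g)$ by Lemma \ref{local}(2). By induction $g^{-1}\g\in\cS$, so $\g\in\cS$.

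Suppose it visits $\g$ before $g$. Then $\g'=\g^{-1}g$ lies in $\cR$, and $\g^{-1}z\in\bF_*\cap\g'\bF_*$. Lemma \ref{local}(2) gives $\g'\bF_{3/2}\subset\bF_{3/2}$, that is, $g\bF_{3/2}\subset\g\bF_{3/2}$. This is impossible, because $g\bF_{3/2}$ meets $\bF_1$.
\end{proof}

\begin{lemma}\label{free}
The semigroup $\cS$ is freely generated by $\cA=\cS\setminus\cS^2$. Moreover $\sum_{a\in\cA}e^{-h_0\ell(a)}<\infty$, and the series $\sum_{w\in\cS}e^{-s\ell(w)}$ has critical exponent $h$.
\end{lemma}

\begin{proof}
On $\cS$ we have $\ell\ge T$ and $\ell(uv)\ge\ell(u)+\ell(v)-1$, so $\cA$ generates $\cS$. Fix $z'\in\bP_1$ and $z\in\bF_1$ at distance $T+1$ from $p$. Suppose $au=a'u'$, with $a,a'\in\cA$ and $u,u'\in\cS\cup\{1\}$. Then $[z',auz]$ visits both $a$ and $a'$. If $a\ne a'$, Lemma \ref{closing} puts one of them in $\cS^2$. Hence $a=a'$, and freeness follows.

For $a\in\cA$, the segment $[z',az]$ visits $1$ and $a$. By Lemma \ref{closing} it visits nothing in between. So it has no tangent vector in $\Gamma\cU$ at distance more than $2T+3$ from both ends. Thus $\cA\subset\Gamma_0$.

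Let $\g\in\Gamma\setminus\Gamma_0$. Consider the times in $[T+1,\ell(\g)-T-1]$ at which $[p,\g p]$ is tangent to $\Gamma\cU$. Choose two of them, within $1$ of their infimum and supremum, and let $g$ and $g'$ be the elements visited then. The factors of $\g=g\cdot(g^{-1}g')\cdot(g'^{-1}\g)$ lie in $\Gamma_0$, $\cS\cup\{1\}$ and $\Gamma_0$, and their lengths add up to $\ell(\g)+O(1)$. So for $s\ge h_0$, convergence of the series over $\cS$ implies convergence of the series over $\Gamma$.
\end{proof}

Elements of $\cA$ are called \emph{letters}, and elements of $\cS\cup\{1\}$ are called \emph{words}. We write $|w|$ for the number of letters of $w$. Let $w=a_1\cdots a_n$ and $x,y\in D$. By Lemma \ref{local}, the segment $[x,wy]$ passes successively through points $a_1\cdots a_kx_k$ with $x_k\in D$. We call $x_0=x,x_1,\dots,x_n=y$ its \emph{crossing points}.

\subsection{From words to closed geodesics}

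\begin{proposition}\label{coding}
There is $h_1<h$ such that
\[\#P(t)=\sum_{w\in\cS,\ \ell_\infty(w)\le t}\frac1{|w|}+O(e^{h_1t}).\]
\end{proposition}

\begin{proof}
Let $w\in\cS$. The function $x\mapsto\Phi_w(x,x)$ has Hessian within $4\epsilon_0$ of $I$, and its gradient at $0$ has norm less than $3\rho$. So it has a unique critical point $x_w\in D$, and $[x_w,wx_w]$ extends to an axis of $w$. Any nearby axis would cross $D$ at another critical point. Since the union of the axes is connected, $w$ has only one axis. Note also that $|\ell_\infty(w)-\ell(w)|\le1$.

Call a conjugacy class \emph{good} if one of its elements has an axis tangent to $\cU$. A class that is not good has a representative in $\Gamma_0$ with $\ell\le\ell_\infty+2\diam M$. So there are $O(e^{h_0t})$ such classes with $\ell_\infty\le t$. Each contains $O(t)$ words. Indeed, a word in the class is determined by the tangent vector of its axis at $x_w$, and by (L2) these vectors are at least $T$ apart along the unique closed geodesic in the class.

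Now let $\g$ have the axis $c_\zeta$ with $\zeta\in\cU$. Long segments of $c_\zeta$ visit $1$ and later $\g$, so $\g\in\cS$. Suppose that $w=g\g g^{-1}$ also lies in $\cS$. Its axis is $gc_\zeta$. Hence, for large $k$, the geodesic $c_\zeta$ crosses $D$ and later $g^{-1}w^kD$. Far points of $c_\zeta$ in the future lie in $\bF_{1/10}$, and the points $w^{-j}x_w$ lie in $\bP_{1.1}$. So Lemma \ref{local}(3) gives $g^{-1}w^k\in\cR$ and $g^{-1}w^kp\in\bF_{1/5}$. Therefore $w^k\bF_*\subset g\bF_*$, and likewise $w^{-k}\bP_*\subset g\bP_*$.

A segment from $w^{-k}\bP_*$ to $w^k\bF_*$ thus visits both $1$ and $g$. By Lemma \ref{closing}, $g$ or $g^{-1}$ is a word. Then $wg=g\g$ or $g^{-1}w=\g g^{-1}$ is an identity in a free monoid, and it forces $w$ to be a cyclic rotation of $\g$. Conversely, every rotation of $\g$ is conjugate to $\g$.

So each good class contains exactly one rotation class of words. This rotation class contributes $1$ to the sum unless it consists of proper powers. The number of proper powers with $\ell_\infty\le t$ is at most $e^{ht/2+o(t)}$.
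\end{proof}

\subsection{Density of crossing points}

\begin{lemma}\label{dense}
\begin{enumerate}
\item There is $o\in\cS$ with $op\in\bF_{1/5}$ and $o^{-1}p\in\bP_{1/5}$.
\item For every $\ve>0$ there is a finite set $V\subset\cS$ with the following property. If $z'\in\bP$ and $|y+\kappa(z')|\le\rho/2$, then some $v\in V$ satisfies
\[|\xi(z',z)-y|\le\ve\qquad\text{for all }z\in v(\bF\cup D).\]
\end{enumerate}
\end{lemma}

\begin{proof}
A unit vector $\zeta$ close to $\zeta_0$ and based on $D$ is described by its foot point $y$ and by the restriction $\hat\zeta$ of $\langle\zeta,\cdot\rangle$ to $T_yD$. Let $Z$ be the bounded open set of such vectors with $|y|<5\rho$ and $|\hat\zeta+Q^+y|<0.7\rho$. If $\zeta\in Z$ and $z=c_\zeta(t)$ with $t\ge T+1$, then $\nabla\beta_z(y)=-\hat\zeta$. So $z\in\bF_{0.8}$ by (L1).

Suppose that $\zeta\in Z$ has dense forward orbit in $SM$. Then $c_\zeta$ is tangent to $g_1\cU,g_2\cU,\dots$ at widely separated times tending to infinity. By Lemma \ref{local}(3) and \eqref{e:core}, $g_k\in\cS$. For $\zeta=\zeta_0$, the same estimates show that $o=g_1$ satisfies (1).

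By Lemma \ref{closing}, $g_k^{-1}g_{k+1}\in\cS$. Hence $|g_k|\ge k$, and $\|G_{g_k}\|\le\theta^k$ by \eqref{e:slopes}. For $z\in g_k(\bF\cup D)$, both $[y,z]$ and $c_\zeta$ cross $g_kD$. Therefore
\[|\nabla\beta_z(y)+\hat\zeta|\le\theta^k .\]
Given $\ve'>0$, choose a finite $\ve'$-dense subset of $Z$ consisting of vectors with dense forward orbit. Choose $k$ with $\theta^k\le\ve'$, and let $V$ consist of the corresponding elements $g_k$.

If $z'$ and $y$ are as in (2), then $(y,\nabla\beta_{z'}(y))\in Z$ by (L1). Let $v\in V$ come from a point of our subset within $\ve'$ of this pair. Then $|\nabla(\beta_{z'}+\beta_z)(y)|\le C\ve'$ for all $z\in v(\bF\cup D)$. Uniform convexity gives $|\xi(z',z)-y|\le C\ve'$.
\end{proof}

\section{The roof function and the Gibbs measure}
\subsection{The roof function}
For $w\in\cS$ put $N(w)=\sup_{D\times D}\|G_w\|$, and put $N(1)=1$. By \eqref{e:slopes},
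\begin{equation}\label{e:N}
N(uwv)\le\theta^{|u|+|v|}N(w).
\end{equation}
Define $R_w(x,y)=\Phi_w(x,y)-\Phi_w(x,0)-\Phi_w(0,y)+\Phi_w(0,0)$. Both $R_w$ and its gradient are bounded by $N(w)$.

\begin{lemma}\label{distance}
Let $w\in\cS$, $z'\in\bP$ and $z\in\bF$. Put $x^*=\xi(z',wp)$ and $y^*=\xi(w^{-1}p,z)$. Then
\[d(z',wz)=d(z',wp)+d(p,wz)-\ell(w)+R_w(x^*,y^*)+O(N(w)^2).\]
\end{lemma}

\begin{proof}
The segment $[z',wz]$ crosses $D$ and then $wD$. So its length is the minimum over $D\times D$ of
\[(\beta_{z'}+\beta_{wp})(x)+(\beta_{w^{-1}p}+\beta_z)(y)-\ell(w)+R_w(x,y).\]
The first two terms are uniformly convex. Their minima are $d(z',wp)$ and $d(p,wz)$, attained at $x^*$ and $y^*$. Adding the $N(w)$-Lipschitz function $R_w$ changes the minimum by $R_w(x^*,y^*)+O(N(w)^2)$.
\end{proof}

Let $\sigma$ be the shift on $\cA^{\NN}$, and let $[w]$ be the cylinder of sequences beginning with $w$. For $\w\ne\w'$ with longest common prefix $w$, put $d_N(\w,\w')=N(w)$. This is a metric, and $d_N(u\w,u\w')\le\theta^{|u|}d_N(\w,\w')$.

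For a word $u$ with $k$ letters, define
\[\tau_k(u\w)=\lim_{j\to\infty}\big(\ell(u\w_1\cdots\w_j)-\ell(\w_1\cdots\w_j)\big).\]
Lemma \ref{distance} with $z'=u^{-1}p$ gives $\ell(uwv)-\ell(wv)=\ell(uw)-\ell(w)+O(N(w))$. So the limit exists. Together with Lemma \ref{local}(2), this also gives
\begin{equation}\label{e:tau}
|\tau_k(u\w)-\ell(u)|\le1,\qquad|\tau_k(u\w)-\tau_k(u\w')|\le C\,d_N(\w,\w'),
\end{equation}
with $C$ independent of $u$. The function $\tau_k$ is the $k$th Birkhoff sum of $\tau=\tau_1$, and $\tau_{|w|}(www\cdots)=\ell_\infty(w)$.

\subsection{The Gibbs measure}
Let $\cB$ be the Banach space of bounded functions that are Lipschitz for the metric $\theta^{|w|}$, where $w$ is the longest common prefix. It contains the bounded $d_N$-Lipschitz functions. By Lemma \ref{free} and \eqref{e:tau}, the operators
\[\cK_sf(\w)=\sum_{a\in\cA}e^{-s\tau(a\w)}f(a\w)\]
are bounded on $\cB$ and holomorphic in $s$ for $\re s>h_0$.

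We use the Ruelle--Perron--Frobenius theorem for a summable H\"older potential on a countable full shift \cite[Chapter 2]{MU}, \cite{Sa}. For real $s>h_0$, it says that $\cK_s$ has a simple leading eigenvalue $e^{\Pi(s)}$, that the rest of the spectrum lies in a smaller disc, and that the eigenfunction is bounded above and away from zero. It also gives a shift-invariant Gibbs probability measure, for which $[w]$ has mass comparable to $e^{-s\ell(w)-|w|\Pi(s)}$. In particular $\sum_{|w|=n}e^{-s\ell(w)}\asymp e^{n\Pi(s)}$. Since $\Pi$ is continuous, Lemma \ref{free} gives $\Pi(h)=0$.

Let $\mu$ be the Gibbs measure for $s=h$, extended to $\cA^\ZZ$ when convenient. All probabilities below refer to $\mu$. We have
\begin{equation}\label{e:gibbs}
\mu[w]\asymp e^{-h\ell(w)},\qquad\mu[uwv]\asymp\mu[u]\,\mu[w]\,\mu[v].
\end{equation}
The eigenfunction $\varphi=\lim_n\cK_h^n1$ has a $d_N$-Lipschitz logarithm by \eqref{e:tau}.

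\begin{lemma}\label{prob}
\begin{enumerate}
\item For every $\ve>0$ there is $c>0$ such that the following holds for all large $\ell_0$. Given any finite block of letters, the next $m$ letters on a given side satisfy $\sum_{\ell(a)>\ell_0}\ell(a)\le\ve m$ with conditional probability at least $1-e^{-cm}$. In particular, their total length is at most $Cm$ with conditional probability at least $1-e^{-cm}$.
\item Let $(\mathcal F_k)$ be a filtration. Consider finitely many \emph{trials} $\cE_k\in\mathcal F_k$ and \emph{successes} $\cE_k'\subset\cE_k$, with $\cE'_k\in\mathcal F_{k+L}$. Suppose that $\mu(\cE_k'\mid\mathcal F_k)\ge q_0>0$ on $\cE_k$. Then there is $c=c(q_0,L)>0$ such that, for every $q$, the probability of at least $q$ trials and fewer than $cq$ successes is at most $Le^{-cq}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $s=h-h_0$. By \eqref{e:gibbs}, the conditional expectation of $\exp(s\ell(a)1_{\ell(a)>\ell_0})$ for the next letter $a$ is at most $1+C\sum_{\ell(a)>\ell_0}e^{-h_0\ell(a)}$. This is at most $e^{s\ve/2}$ for large $\ell_0$. Iterate and apply Markov's inequality.

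(2) Along each residue class modulo $L$, the products of the factors $2^{-1_{\cE'_k}}(1-q_0/2)^{-1_{\cE_k}}$ form a supermartingale. Some class contains at least $q/L$ trials. Apply Markov's inequality again.
\end{proof}

\section{Non-integrability at every scale}
The aim of this section is to show that a typical sequence contains many subwords $w$ for which $N(w)$ has a prescribed size and $\|G_w\|$ is everywhere comparable to $N(w)$.

\subsection{Higher derivatives}
For an integer $r\ge1$, to be chosen later, put
\[N_r(w)=\max_{0\le s\le r}\ \sup_{D\times D}\|\nabla^sG_w\|,\qquad N_-(w)=\inf_{D\times D}\|G_w\|.\]
Both are equal to $1$ for the empty word. By \eqref{e:slopes},
\begin{equation}\label{e:lower}
N_-(uwv)\ge e^{-\Lambda(\ell(u)+\ell(v))}N_-(w).
\end{equation}
By Section 2.1, there is $\iota=\iota(r)>0$ such that $\|\Phi_a\|_{C^{r+2}}\le\theta^{-\ell(a)/\iota}$ for all letters $a$. Given $\ell_0$, we call $a_1\cdots a_n$ \emph{tame} if
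\[\ell(a_k)\le\ell_0+\iota\min(k-1,n-k)\qquad\text{for all }k.\]

\begin{lemma}\label{tame}
There is $C_1=C_1(r,\ell_0)\ge1$ such that every tame word $W$ satisfies $N_r(W)\le C_1$ and the following. Suppose $W=uwv$ with $w\in\cS$ and $|u|=|v|=k\ge1$. Let $\Psi(x,y)\in D\times D$ be the pair of crossing points of $[x,Wy]$ at the two ends of $w$. Then
\[N_r(W)\le C_1\theta^{2k}\max_{0\le s\le r}\Big(\theta^{sk}\sup_{\Psi(D\times D)}\|\nabla^sG_w\|\Big).\]
\end{lemma}

\begin{proof}
Write $W=a_1\cdots a_n$; we may assume $n\ge2$. Put $d_i=\min(i,n-i)$. The crossing points $x_i(x,y)$ satisfy
\begin{equation}\label{e:EL}
\partial_2\Phi_{a_i}(x_{i-1},x_i)+\partial_1\Phi_{a_{i+1}}(x_i,x_{i+1})=0\qquad(0<i<n).
\end{equation}
The linearization in $x_1,\dots,x_{n-1}$ is a symmetric block tridiagonal matrix $\cH$. Its diagonal blocks are within $2\epsilon_0$ of $I$. Its off-diagonal blocks are the matrices $G_i=G_{a_i}(x_{i-1},x_i)$ and their transposes.

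Consider the submultiplicative norm $\|B\|_\theta=\sup_i\sum_j\theta^{-|i-j|}\|B_{ij}\|$. Every principal submatrix $\cH'$ of $\cH$ satisfies $\|\cH'-I\|_\theta\le1/2$, so $\|\cH'^{-1}\|_\theta\le2$. In particular, $\cH^{-1}$ preserves bounds of the form $C\theta^{d_i}$ on sequences, up to a factor $2$.

We claim that
\begin{equation}\label{e:cross}
\|\nabla^sx_i\|\le C\theta^{d_i}\qquad(1\le s\le r).
\end{equation}
For $s=1$, differentiating \eqref{e:EL} gives a linear system for $\cH$ whose right side is bounded and supported at $i=1$ and $i=n-1$. For $s\ge2$, the $i$th entry of the right side is a sum of terms. Each is a derivative of $\Phi_{a_i}$ or $\Phi_{a_{i+1}}$ applied to at least two lower order derivatives of $x_{i-1},x_i,x_{i+1}$. By tameness and induction, each term is at most $C\theta^{-d_i}\theta^{2d_i}$. This proves \eqref{e:cross}.

In the same way, every derivative of order $1,\dots,r$ of $G_i$, or of a block in the $i$th row of $\cH$, is at most $C\theta^{-d_i}\theta^{d_i}=C$. So the derivatives of $\cH'$, and hence those of $\cH'^{-1}$, are bounded in the norm $\|\cdot\|_\theta$. As functions of $(x,y)$, therefore,
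\begin{equation}\label{e:inverse}
\|G_i\|_{C^r}\le C,\qquad\|(\cH'^{-1})_{ij}\|_{C^r}\le C\theta^{|i-j|}.
\end{equation}
Since $G_W=-G_1(\cH^{-1})_{1,n-1}G_n$, the first assertion follows.

For the second, apply \eqref{e:prod} to $(uw)v$ and then to $uw$. This gives
\[G_W=(G_uK^{-1})\,(G_w\circ\Psi)\,(K'^{-1}G_v).\]
The last factor is $-\partial x_{n-k}/\partial x_n$ with $x_0$ fixed, so it equals $(\cH^{-1})_{n-k,n-1}G_n$. The first factor is the transpose of $-\partial x_k/\partial x_0$ with $x_{n-k}$ fixed. So it equals $G_1(\cH'^{-1})_{1k}$, where $\cH'$ has the indices $1,\dots,n-k-1$. By \eqref{e:inverse}, both factors have $C^r$ norm at most $C\theta^k$. By \eqref{e:cross}, the derivatives of $\Psi$ of order $1,\dots,r$ are at most $C\theta^k$. The chain rule completes the proof.
\end{proof}

For $w\in\cS$ define
\[B_w=\{(x,y):|x+\kappa(wp)|\le\rho/2,\ |y+\kappa(w^{-1}p)|\le\rho/2\}\subset D\times D.\]
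Let $o$ be the word from Lemma \ref{dense}(1). By parts (1) and (2) of Lemma \ref{local},
\begin{equation}\label{e:box}
\Psi(D\times D)\subset B_w\quad\text{if $u$ ends with $o$ and $v$ begins with $o$.}
\end{equation}

\subsection{Recurrence of balanced words}
Given $r$, $\ell_0$ and $C_0\ge1$, we call a word $w$ \emph{balanced} if it is empty, or if it is tame and
\[N_r(w)\le C_0N_-(w).\]
Suppose that $w$ occurs at a given position in a two-sided sequence. Let $w_k$ be the word obtained by adding to it the next $k$ letters on each side.

\begin{proposition}\label{recurrence}
One can choose $r$, $\ell_0$, $C_0$ and $C,c>0$ so that the following holds for every balanced word $w$. Given $w$, the conditional probability that none of $w_1,\dots,w_m$ is balanced is at most $Ce^{-cm}$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of constants.} By Lemma \ref{prob}, there are $C_2$ and $\alpha>0$, independent of $r$, such that the following hold with conditional probability at least $1-Ce^{-cm}$:
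\begin{enumerate}
\item[(a)] the $2m$ letters added to $w$ have total length at most $C_2m$;
\item[(b)] $w_{k+|o|}=ow_ko$ for at least $4\alpha m$ times $k\in[1,m]$.
\end{enumerate}
Fix $r$ with
\begin{equation}\label{e:r}
r\log(1/\theta)\ge2\Lambda C_2/\alpha.
\end{equation}
This determines $\iota$. Since $w$ is tame or empty, only added letters can prevent $w_k$ from being tame. An added letter $a$ can do so only if $\ell(a)>\ell_0$, and then for at most $1+\ell(a)/\iota$ values of $k$. Fix a letter $a_*$. By Lemma \ref{prob}(1), we can fix $\ell_0\ge\ell(a_*)$ so that, with conditional probability at least $1-Ce^{-cm}$,
\begin{enumerate}
\item[(c)] $w_k$ is tame for all but at most $\alpha m/2$ times $k\in[1,m]$.
\end{enumerate}
Next fix $L\ge|o|$ with $C_1\theta^{2L}\le1$.

The sets $B_W$, for $W\in\cS$, are translates of one convex body. By the Arzel\`a--Ascoli theorem there is $\ve>0$ such that, for all $W\in\cS$,
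\begin{equation}\label{e:flat}
\sup_{B_W}\|G_W\|\le\ve N_r(W)\quad\Longrightarrow\quad\max_{s<r}\ \sup_{B_W}\|\nabla^sG_W\|\le\theta^{rL}N_r(W).
\end{equation}
We call $W$ \emph{flat} if the inequality on the left holds.

\emph{Step 2: a word that is not flat can be balanced.} Let $W$ be tame and not flat, with $\theta^{|W|}\le\ve/16$. Choose $(x^*,y^*)\in B_W$ with $\|G_W(x^*,y^*)\|>\ve N_r(W)$. By Lemma \ref{dense}(2), there is $v$ in a fixed finite set with $|\xi(W^{-1}p,z)-y^*|\le\ve/8$ for all $z\in v(\bF\cup D)$. Choose $u$ for $x^*$ by time reversal. Pad $u$ on the left and $v$ on the right with copies of $a_*$, up to a common number $L'$ of letters. If $L'$ is a large enough constant, then $uWv$ is tame.

Let $(x',y')$ be any pair of crossing points for $uWv$ at the ends of $W$. Then $y'=\xi(W^{-1}x',z)$ for some $z$ as above. The gradients of $\beta_{W^{-1}x'}$ and $\beta_{W^{-1}p}$ differ by at most $N(W)$, so
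\[|y'-y^*|\le\ve/8+2N(W)\le\ve/4.\]
Likewise $|x'-x^*|\le\ve/4$. Hence $\|G_W(x',y')\|\ge\ve N_r(W)/2$, and \eqref{e:slopes} gives $N_-(uWv)\ge cN_r(W)$. On the other hand, $N_r(uWv)\le C_1N_r(W)$ by Lemma \ref{tame}. Fix $C_0\ge C_1/c$. Then $uWv$ is balanced.

Thus, whenever $w_k$ is tame and not flat and $k$ exceeds a fixed constant, $w_{k+L'}$ is balanced with conditional probability bounded away from zero.

\emph{Step 3: many words are not flat.} Assume (a), (b) and (c), with $m$ large. Call $k\in[1,m-L]$ \emph{useful} if $w_{k+|o|}=ow_ko$ and both $w_k$ and $w_{k+L}$ are tame. There are at least $2\alpha m$ useful times.

Fix a residue class modulo $L$, and consider the times $k\in[1,m]$ in it at which $w_k$ is tame. By Lemma \ref{tame}, $N_r(w_k)$ is nonincreasing along these times, and its first value is at most $C_1N_r(w)$. If $k$ is useful and $w_k$ is flat, then Lemma \ref{tame}, \eqref{e:box} and \eqref{e:flat} give
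\[N_r(w_{k+L})\le\theta^{rL}N_r(w_k).\]
But by \eqref{e:lower} and (a),
\[N_r(w_k)\ge N_-(w_k)\ge C_0^{-1}e^{-\Lambda C_2m}N_r(w)\qquad(k\le m).\]
So the class contains at most $(\Lambda C_2m+\log(C_0C_1))/(rL\log(1/\theta))$ useful times with $w_k$ flat. Summing over the $L$ classes and using \eqref{e:r}, there are at most $\alpha m$ such times in all. Hence $w_k$ is tame and not flat for at least $\alpha m$ times $k\le m$.

By Step 2 and Lemma \ref{prob}(2), one of $w_1,\dots,w_{m+L'}$ is balanced outside an event of conditional probability at most $Ce^{-cm}$.
\end{proof}

From now on $r$, $\ell_0$ and $C_0$ are fixed.

\subsection{Balanced words of prescribed size}
Write $w_{ij}=\w_{i+1}\cdots\w_j$. For even integers $i\le j$, let $m(i,j)$ be the least $m\ge0$ such that $w_{i+m,j-m}$ is balanced. It exists because the empty word is balanced. A \emph{chain} is a sequence of such pairs $(i_l,j_l)$ in $[0,2n]^2$ that is strictly increasing in both coordinates.

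\begin{lemma}\label{chain}
For every $\ve>0$ there are $m_0,C,c>0$ such that, outside an event of probability at most $Ce^{-cn}$, every chain has at most $\ve n$ members with $m(i_l,j_l)\ge m_0$.
\end{lemma}

\begin{proof}
We first split the event $m(i,j)=m$ into two one-sided events. On this event $w_{ij}=uwv$, where $w$ is balanced and $(u,v)$ lies in a set $\cE_w\subset\cA^m\times\cA^m$ determined by $w$. By Proposition \ref{recurrence} and \eqref{e:gibbs}, $(\mu\otimes\mu)(\cE_w)\le Ce^{-2cm}$. Let $\cE^-(i,j,m)$ be the event that $w$ is balanced and
\[\mu\{v':(u,v')\in\cE_w\}>e^{-cm}.\]
Let $\cE^+(i,j,m)$ be the event that $m(i,j)=m$ and $\cE^-(i,j,m)$ fails. Both events depend only on $w_{ij}$. By Markov's inequality and \eqref{e:gibbs},
\begin{equation}\label{e:onesided}
\begin{aligned}
\mu(\cE^-(i,j,m)\mid\w_{i+m+1},\dots,\w_{2n})&\le Ce^{-cm},\\
\mu(\cE^+(i,j,m)\mid\w_1,\dots,\w_{j-m})&\le Ce^{-cm}.
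\end{aligned}
\end{equation}

Suppose some chain has more than $\ve n$ members with $m_l:=m(i_l,j_l)\ge m_0$. Apply Vitali's covering lemma to the corresponding intervals $[l-m_l,l+m_l]$. It gives a disjoint subfamily with $\sum m_l\ge\ve n/9$. Since $|i_l-i_{l'}|$ and $|j_l-j_{l'}|$ are at least $|l-l'|$, the left windows $(i_l,i_l+m_l]$ of this subfamily are disjoint and ordered. So are the right windows $(j_l-m_l,j_l]$. Passing to a further subfamily, we may assume that $\sum m_l\ge\ve n/18$ and that the events $\cE^\pm(i_l,j_l,m_l)$ all occur with the same sign.

Fix such a list of triples and a sign. Reveal the letters from left to right for the sign $+$, and from right to left for the sign $-$. By \eqref{e:onesided}, the probability that all the events occur is at most
\[\prod_lCe^{-cm_l}\le e^{-c\ve n/36}\]
if $m_0$ is large. The list is determined by the three sets $\{i_l\}$, $\{j_l\}$ and $\{j_l-m_l\}$, each with at most $2n/m_0$ elements. For large $m_0$, there are at most $Ce^{c\ve n/72}$ such lists. The union bound finishes the proof.
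\end{proof}

\begin{proposition}\label{level}
There are $C_3,c>0$ with the following property. Let $0<\lambda<1/C_3$ and $n\ge C_3\log(1/\lambda)$. Outside an event of probability at most $C_3e^{-cn}$, there are at least $cn$ indices $j\le2n$ for which some $w_{ij}$, $0\le i<j$, is balanced and satisfies
\[\lambda/C_3\le N(w_{ij})\le C_3\lambda.\]
\end{proposition}

\begin{proof}
Let $x_k$ be the crossing points of $[p,w_{0,2n}p]$. Put $g(i,j)=\|G_{w_{ij}}(x_i,x_j)\|$ for $i<j$, and $g(i,i)=1$. By \eqref{e:slopes}, adding a letter $a$ at either end multiplies $g$ by a number in $[e^{-\Lambda\ell(a)},\theta]$.

For even $i\in[0,n]$, let $j(i)$ be the least even $j>i$ with $g(i,j)\le\lambda$. Then $j(i)\le2n$, and $j(i)$ is nondecreasing in $i$. If $i<i'$ and $j(i)=j(i')=j$, then
\[\lambda<g(i,j-2)\le\theta^{i'-i}g(i',j-2)\le\theta^{i'-i}e^{\Lambda(\ell(\w_{j-1})+\ell(\w_j))}\lambda.\]
So the value $j$ is taken at most $C(\ell(\w_{j-1})+\ell(\w_j))$ times. If $q$ distinct values are taken, then for any threshold $\ell_1$,
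\[\frac n2\le2C\ell_1q+C\sum_{k\le2n,\ \ell(\w_k)>\ell_1}\ell(\w_k).\]
By Lemma \ref{prob}(1), outside an event of exponentially small probability, $q\ge c_1n$ and $\sum_{k\le2n}\ell(\w_k)\le Cn$. These constants do not depend on $\lambda$. Choosing one $i$ for each value gives a chain with at least $c_1n$ members.

Apply Lemma \ref{chain} with $\ve=c_1/4$, and discard the members with $m(i,j)\ge m_0$. Discard also those for which the letters within distance $m_0+2$ of $i$ or $j$ have total length greater than $\ell_2$. There are at most $Cm_0n/\ell_2\le c_1n/4$ of these, if $\ell_2$ is a large enough constant.

For each remaining member, with $m=m(i,j)$, the word $w=w_{i+m,j-m}$ is balanced and
\[e^{-\Lambda\ell_2}\lambda\le g(i+m,j-m)\le e^{\Lambda\ell_2}\lambda.\]
Since $w$ is balanced, $N(w)$ lies between $g(i+m,j-m)$ and $C_0g(i+m,j-m)$. For large $C_3$ this is the required bound. It also shows that $w$ is nonempty, as $C_3\lambda<1$. The right ends $j-m$ take at least $c_1n/(2m_0)$ distinct values.
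\end{proof}

Balanced words have the non-integrability that we need.

\begin{lemma}\label{UNI}
There are $c_2\in(0,1)$ and a finite set $V'\subset\cS$ with the following property. For each balanced $w$ with $N(w)\le c_2$, there are $u_1,u_2,v_1,v_2\in V'$ such that
\[\Delta=\tau_L(\tilde u_1\w^1)-\tau_L(\tilde u_2\w^1)-\tau_L(\tilde u_1\w^2)+\tau_L(\tilde u_2\w^2)\]
satisfies $c_2N(w)\le|\Delta|\le CN(w)$. Here $\w^j\in[wv_j]$ are arbitrary, and $\tilde u_i$ are any words ending with $u_i$ that have the same number $L$ of letters.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{e:tau}. Let $(x^0,y^0)$ be the center of $B_w$, and put $G^0=G_w(x^0,y^0)$. Choose unit vectors $e,e'$ with $e^{\mathsf T}G^0e'=\|G^0\|$, and recall that $\|G^0\|\ge N_r(w)/C_0$. Put $t=\min(\rho/2,1/(100C_0))$.

By Lemma \ref{dense}(2), we can choose $u_i,v_j$ in a fixed finite set so that, for all $z_j\in v_j(\bF\cup D)$, the points
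\[x_i=\xi(\tilde u_i^{-1}p,wp),\qquad y_j=\xi(w^{-1}p,z_j)\]
satisfy the following: $x_1,x_2,y_1,y_2$ are within $t/100$ of $x^0+te$, $x^0$, $y^0+te'$, $y^0$ respectively. By Lemma \ref{distance}, the alternating sum of the four distances $d(\tilde u_i^{-1}p,wz_j)$ equals
\[\int_0^1\!\!\int_0^1(x_1-x_2)^{\mathsf T}\,G_w\big(x_2+s(x_1-x_2),\,y_2+s'(y_1-y_2)\big)\,(y_1-y_2)\,ds\,ds'+O(N(w)^2).\]
On the domain of integration, $\|G_w-G^0\|\le3tN_r(w)\le0.03\|G^0\|$. So the integral is at least $t^2\|G^0\|/2\ge t^2N(w)/(2C_0)$. Finally, $\Delta$ is a limit of such alternating sums.
\end{proof}

\section{Using cancellation}
For a word $u$ with $k$ letters, put $\mathsf p_u(\w)=e^{-h\tau_k(u\w)}\varphi(u\w)/\varphi(\w)$. Define
\[\cL_bf(\w)=\sum_{a\in\cA}\mathsf p_a(\w)e^{-ib\tau(a\w)}f(a\w),\qquad\cL=\cL_0.\]
Then $\cL1=1$, $\int\cL f\,d\mu=\int f\,d\mu$ and $\cK_{h+ib}f=\varphi\,\cL_b(f/\varphi)$. Also $\mathsf p_u\asymp\mu[u]$, and the functions $\log\mathsf p_u$ are uniformly Lipschitz. In this section, Lipschitz always refers to $d_N$. Let $\|f\|_N$ be the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$.

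\begin{proposition}\label{dolgopyat}
For every $b_0>0$ there are $C,c>0$ such that, for all $|b|\ge b_0$ and $n\ge0$,
\[\|\cL_b^nf\|_\infty\le C(1+|b|)^Ce^{-cn}\|f\|_N.\]
\end{proposition}

\begin{proof}
The constants in this proof may depend on $b_0$, but not on $b$.

\emph{Step 1: majorants.} Call a pair $(f,H)$ \emph{admissible} if $H>0$, $|f|\le H$, $\log H$ is $E|b|$-Lipschitz, and
\[|f(\w)-f(\w')|\le E|b|\,d_N(\w,\w')H(\w)\quad\text{whenever }E|b|\,d_N(\w,\w')\le1.\]
Put $\bar H=(\cL H^2)^{1/2}$. Then $|\cL_bf|\le\cL H\le\bar H$, and $\log\bar H$ is $(C+\theta E|b|)$-Lipschitz. For $\w,\w'$ as above, \eqref{e:tau} gives
\[|\cL_bf(\w)-\cL_bf(\w')|\le(C+\theta E)|b|\,d_N(\w,\w')\bar H(\w),\]
with $C$ independent of $E$. Fix $E\ge\max(1,1/b_0)$ so large that both constants are at most $E|b|/2$. Then $(\cL_bf,\chi\bar H)$ is admissible provided that
\begin{equation}\label{e:chi}
\tfrac12\le\chi\le1,\qquad\log\chi\text{ is }\tfrac12E|b|\text{-Lipschitz},\qquad|\cL_bf|\le\chi\bar H.
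\end{equation}

\emph{Step 2: cancellation.} Fix $L$, larger than the number of letters of each word in $V'$, with $E\theta^L\le c_2/100$. Put $\lambda=\ve/|b|$, where $\ve>0$ is a small constant. Call $w$ \emph{marked} if it is balanced and $\lambda/C_3\le N(w)\le C_3\lambda$. We choose $\ve$ so that Proposition \ref{level} applies, and so that marked words satisfy $N(w)\le c_2$, $E|b|N(w)\le1$, and $|b\Delta|\le1$ in Lemma \ref{UNI}.

We claim that there is $\eta_0>0$ such that, for every admissible $(f,H)$ and every marked $w$, some $v\in V'$ satisfies
\begin{equation}\label{e:cancel}
|\cL_b^Lf|\le(1-\eta_0)(\cL^LH^2)^{1/2}\quad\text{on }[wv].
\end{equation}
Take $u_i,v_j$ from Lemma \ref{UNI}, and obtain $\tilde u_i\in\cA^L$ by padding with $a_*$. Put $t=c_2|b|N(w)$, so that $c\le t\le1$. On $[\tilde u_iw]$, the function $\log H$ varies by at most $t/100$, and $f$ varies by at most $tH/100$.

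If $|f|\le H/2$ at some point of $[\tilde u_iw]$, then $|f|\le3H/4$ on all of it, and we take $v=v_1$. Otherwise the argument of $f$ varies by at most $t/10$ on each $[\tilde u_iw]$. Consider the difference of the arguments of the two terms of $\cL_b^Lf(\w)$ indexed by $\tilde u_1$ and $\tilde u_2$. By Lemma \ref{UNI}, between any point of $[wv_1]$ and any point of $[wv_2]$ it changes by an amount of absolute value between $t/2$ and $2$. So on one of these cylinders, say $[wv]$, it stays at distance at least $t/4$ from $2\pi\ZZ$. For two complex numbers whose arguments differ in this way,
\[|z_1+z_2|\le\max_i|z_i|+(1-ct^2)\min_i|z_i|.\]

In both cases, at each $\w\in[wv]$ we have $|\cL_b^Lf(\w)|\le\sum_{|u|=L}\mathsf p_u(\w)\chi_uH(u\w)$, where all $\chi_u\le1$ and $\chi_u\le1-c$ for some $u\in\{\tilde u_1,\tilde u_2\}$. Since $\mathsf p_{\tilde u_i}\ge c$, the Cauchy--Schwarz inequality gives \eqref{e:cancel}.

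\emph{Step 3: iteration.} Assume $\|f\|_N\le1$, and put $f_k=\cL_b^kf$ and $H_0=1$. We define admissible pairs $(f_k,H_k)$ inductively by
\[H_k=(1-\eta1_{Y_k})\bar H_{k-1},\]
where $\eta>0$ is a small constant. For $k<L$ let $Y_k=\emptyset$. For $k\ge L$, let $Y_k$ be the union of the cylinders $[wv_k(w)]$ over all marked $w$, where $v_k(w)$ is given by \eqref{e:cancel} for $(f_{k-L},H_{k-L})$.

Let us check \eqref{e:chi}. By \eqref{e:lower}, $N(wv)\ge c/|b|$ for marked $w$ and $v\in V'$. So $1_{Y_k}$ is $C|b|$-Lipschitz, and the first two conditions hold for small $\eta$. The third is clear outside $Y_k$. If $\eta\le\eta_0/L$, it also holds on $Y_k$, because there
\[H_k\ge(1-\eta)^L(\cL^LH_{k-L}^2)^{1/2}\ge(1-\eta_0)(\cL^LH_{k-L}^2)^{1/2}\ge|f_k|.\]
Using $\chi\,\cL g=\cL(g\cdot\chi\circ\sigma)$ repeatedly, we obtain
\[\int|f_{2n}|^2d\mu\le\int H_{2n}^2\,d\mu=\int(1-\eta)^{2\nu(\w)}d\mu(\w),\]
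where $\nu(\w)=\#\{k\le2n:\sigma^k\w\in Y_k\}$.

\emph{Step 4: counting cancellations.} Say that there is a trial at $j\le2n$ if $w_{ij}$ is marked for some $i\ge L$. Take the largest such $i$, and call the trial a success if the letters after $\w_j$ spell $v_i(w_{ij})$. In that case $\sigma^i\w\in Y_i$. A trial depends only on $\w_1,\dots,\w_j$, and it succeeds with conditional probability bounded away from zero.

By \eqref{e:N}, only boundedly many marked words begin at a given position. Hence Proposition \ref{level} and Lemma \ref{prob}(2) show that, for $n\ge C\log(2+|b|)$, we have $\nu\ge cn$ outside a set of measure $Ce^{-cn}$. Since $\cL_b$ does not increase the $L^2(\mu)$ norm, it follows that for all $n$,
\[\|f_n\|_{L^2(\mu)}\le C(1+|b|)^Ce^{-cn}.\]
Finally, $H_n\le1$, so $|f_n|$ is $2E|b|$-Lipschitz. The spectral gap of $\cL$ on $\cB$ gives
\[|f_{2n}|\le\cL^n|f_n|\le\int|f_n|\,d\mu+C(1+|b|)e^{-cn}.\]
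This proves the proposition for even iterates. Odd iterates follow because $\cL_b$ does not increase the supremum norm.
\end{proof}

\section{Periodic sums and completion of the proof}
Define
\[Z_n(s)=\sum_{|w|=n}e^{-s\ell_\infty(w)},\qquad\Xi(s)=\sum_{n\ge1}\frac{Z_n(s)}n.\]
The second series converges for $\re s>h$.

\begin{proposition}\label{zeta}
There is $\delta_0\in(0,h)$ such that $-\Xi'(s)-1/(s-h)$ extends holomorphically to $\re s>h-\delta_0$, with at most polynomial growth in the strip $h-\delta_0<\re s\le h+1$.
\end{proposition}

\begin{proof}
Let $n\ge2$ and $k=\lfloor n/2\rfloor$. For each $u\in\cA^k$, choose $\w^u\in[u]$ and put $e_u(\w)=e^{-s\tau_k(u\w)}$. If $w\in\cA^n$ begins with $u$, then $|\ell_\infty(w)-\tau_n(w\w^u)|\le C\theta^k$ by \eqref{e:tau}. Hence, for $\re s$ in a compact subset of $(h_0,\infty)$,
\begin{equation}\label{e:Z}
Z_n(s)=\sum_{u\in\cA^k}(\cK_s^{n-k}e_u)(\w^u)+O\big(|s|\theta^ke^{n\Pi(\re s)}\big),
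\end{equation}
and $\sum_u\|e_u\|_N\le C|s|e^{k\Pi(\re s)}$.

First let $s$ be near $h$. By analytic perturbation theory on $\cB$,
\[\cK_s^nf=\lambda_s^n\,\nu_s(f)\,\varphi_s+O(e^{-cn}\|f\|_\cB),\]
where $\lambda_s$ is a simple eigenvalue, $\varphi_s$ and $\nu_s$ are its eigenvector and eigenfunctional, and $\nu_s(\varphi_s)=1$. Here $\lambda_h=1$ and $\lambda_h'=-\int\tau\,d\mu<0$. The function $\varphi_s(u\,\cdot)-\varphi_s(\w^u)$ has norm $O(\theta^k)$ in $\cB$. Therefore
\[\sum_u\varphi_s(\w^u)e_u=\cK_s^k\varphi_s+O(\theta^ke^{k\Pi(\re s)})\quad\text{in }\cB.\]
Insert these two formulas in \eqref{e:Z}. Since $\lambda_s$ and $e^{\Pi(\re s)}$ tend to $1$ as $s\to h$, there is $b_0\in(0,(h-h_0)/3)$ such that
\begin{equation}\label{e:near}
Z_n(s)=\lambda_s^n+O(e^{-cn})\qquad(|s-h|\le3b_0).
\end{equation}
We may also assume that $h$ is the only zero of $1-\lambda_s$ in this disc.

Next, \eqref{e:Z} and Proposition \ref{dolgopyat} give
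\[|Z_n(h+ib)|\le C(1+|b|)^Ce^{-cn}\qquad(|b|\ge b_0).\]
We also have the trivial bound $|Z_n(s)|\le Ce^{Cn}$ for $\re s\ge h-b_0$. For $|b|\ge2b_0$, apply the two-constants theorem to the two halves of the disc $|s-h-ib|\le b_0$ cut by the line $\re s=h$. Seen from $h+ib\pm\delta$, the harmonic measure of the diameter tends to $1$ as $\delta\to0$. So there is $\delta_1\in(0,b_0)$ with
\begin{equation}\label{e:far}
|Z_n(s)|\le C|s|^Ce^{-cn/2}\qquad(|\re s-h|\le\delta_1,\ |\operatorname{Im}s|\ge2b_0).
\end{equation}
By \eqref{e:near}, $\Xi(s)+\log(1-\lambda_s)$ is holomorphic in the disc about $h$. By \eqref{e:far}, $\Xi$ is holomorphic and of polynomial growth in the rest of the strip $|\re s-h|<\delta_1$. It is bounded for $\re s\ge h+\delta_1$. Cauchy's estimates give the proposition with $\delta_0=\delta_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\psi(t)=\sum_{w\in\cS,\ \ell_\infty(w)\le t}\ell_\infty(w)/|w|$, so that $-\Xi'(s)=\int e^{-st}d\psi(t)$. Let $\chi$ be a smooth probability density supported in $[0,1]$, and put $\hat\chi(s)=\int e^{sx}\chi(x)\,dx$. For $0<\eta<1$, Laplace inversion gives
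\[\int\psi(t+\eta x)\chi(x)\,dx=\frac1{2\pi i}\int_{\re s=h+1}-\Xi'(s)\,\frac{e^{st}}s\,\hat\chi(\eta s)\,ds.\]
The function $\hat\chi$ decays faster than any power on vertical strips. By Proposition \ref{zeta}, we may move the contour to $\re s=h-\delta_0/2$. The right side becomes
\[\frac{e^{ht}}h(1+O(\eta))+O(\eta^{-C}e^{(h-\delta_0/2)t}).\]
The left side lies between $\psi(t)$ and $\psi(t+\eta)$. Take $\eta=e^{-\delta_2t}$ with $\delta_2>0$ small. Then $\psi(t)=e^{ht}/h+O(e^{(h-\delta_2)t})$. Partial summation gives
\[\sum_{w\in\cS,\ \ell_\infty(w)\le t}\frac1{|w|}=\int_1^t\frac{d\psi(x)}x=\li(e^{ht})+O(e^{(h-\delta_2)t}).\]
Together with Proposition \ref{coding}, this proves \eqref{e:main} with $\delta=\min(\delta_2,h-h_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Without focal points we have $U\ge0$. A Jacobi field $J$ that lies in both Green bundles satisfies $J'=-U(\zeta)J=U(-\zeta)J$ along its geodesic, so it is parallel. The Green bundles are therefore transverse at every rank one vector. These vectors form a nonempty open set, so (H1) holds. The MME is unique and has full support \cite{LWW,CKP}, so (H2) holds. Theorem \ref{B} applies.
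\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In case (1), the MME is unique and has full support by \cite{CKW1}. In case (2) the same is true by \cite[Corollary C.1]{Wu2}. In that case the Green bundles are also transverse along the hyperbolic closed geodesic, where they are its stable and unstable bundles. By continuity they are transverse on a neighborhood of it. Theorem \ref{B} applies in both cases.
\end{proof}

\end{document}
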